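\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cVdiv}{\mathcal{V}_{\mathrm{div}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
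\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Trees and potentials on the valuation space of a singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cV$ be the space of normalized valuations centered on an
analytically irreducible Noetherian local ring $R$. For
$R=\C[[x,y]]$, Favre and Jonsson showed that $\cV$ is a tree, and that
a Laplace operator identifies potentials with measures on $\cV$. We
determine exactly when $\cV$ is a tree, for $R$ with normal
completion. We then extend the correspondence between potentials and
measures to every dimension and every characteristic, mixed
characteristic included: each measure that does not charge polar sets
is the Monge--Amp\`ere measure of a unique potential, and the
potential satisfies a sharp stability estimate. As an application,
every positive combination of divisorial valuations is the degree
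function of a divisorial filtration.
\end{abstract}
\maketitle

\section*{Introduction}

This paper asks how much of the theory of the valuative tree remains
true at an arbitrary singularity. Let $(R,\fm)$ be a Noetherian local
ring of dimension $n\ge2$ whose completion is a domain. The residue
field is arbitrary, and $R$ need not contain a field. Let $\cV$ be the
set of valuations $\nu:R\to[0,\infty]$ with $\nu(\fm)=1$, ordered by
$\mu\le\nu$ iff $\mu(\phi)\le\nu(\phi)$ for all $\phi\in R$.

When $R=\C[[x,y]]$, Favre and Jonsson proved two basic facts about
$\cV$. It is a tree \cite[Theorem~3.14]{FJ}, and it carries a Laplace
operator that maps positive tree potentials bijectively onto positive
measures \cite[Chapter~7]{FJ}. We find the exact range of validity of
the first fact among normal singularities, and we extend the second to
all dimensions.

\medskip
A \emph{tree} is here a rooted nonmetric tree: a poset with a least
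element, in which each set $\{\mu\ ;\ \mu\le\nu\}$ and each
order-convex chain is isomorphic to a real interval. The \emph{volume}
and the \emph{skewness} of $\nu\in\cV$ are
\[
 \vol(\nu)=\lim_{k\to\infty}k^{-n}e(\{\phi\ ;\ \nu(\phi)\ge k\}),
 \qquad \alpha(\nu)=\vol(\nu)^{-1/(n-1)}\in(0,\infty],
\]
where $e$ denotes the Hilbert--Samuel multiplicity. For $\C[[x,y]]$
this is the skewness of \cite{FJ}.

\begin{thmA}
Suppose that the completion of $R$ is normal. Then $(\cV,\le)$ is a
tree iff the following three conditions hold:
\begin{itemize}
\item[(i)] $n=2$;
\item[(ii)] $\fm$ has exactly one Rees valuation;
\item[(iii)] the dual graph of a good resolution has no cycle.
\end{itemize}
In that case the root is the Rees valuation of $\fm$, every chain has
a supremum, every nonempty subset has an infimum, and $\alpha$ maps
$\{\mu\ ;\ \mu\le\nu\}$ isomorphically onto $[1/e(\fm),\alpha(\nu)]$
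for each $\nu\in\cV$.
\end{thmA}

The conditions hold for every two-dimensional regular local ring. For
the singularity $xy=z^k$ they hold iff $k\le2$, although the dual
graph never has a cycle.

\medskip
The tree thus disappears in dimension three, but the potential theory
does not. An $\fm$-primary ideal $I$ defines a function
$g_I(\nu)=\nu(I)$. We call the functions $g_I/k$, $k\ge1$, \emph{test
functions}. A \emph{potential} is a real-valued function on the set
$\cVdiv$ of divisorial valuations that is a pointwise limit of a net
of test functions. The role of the Laplacian is played by the
\emph{Monge--Amp\`ere measure}, which is determined on ideals by mixed
multiplicities:
\[
 \int_\cV g_J\,d\MA(g_I)=e(I,\dots,I,J).
\]
In Section~\ref{S-pot} we extend $\MA$ by truncation to all potentials
of finite mass. A subset of $\cV$ is \emph{polar} if some increasing
sequence of test functions tends to infinity on it while staying
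bounded at each divisorial valuation. A measure is \emph{nonpolar} if
it vanishes on polar Borel sets.

\begin{thmB}
For every nonpolar measure $\rho$ on $\cV$ there is a unique potential
$g$ of finite mass such that $\MA(g)=\rho$. If $g,g'$ are the
potentials of nonpolar measures $\rho,\rho'$, then
\begin{equation}\label{e-stab}\tag{$*$}
 g(v)-g'(v)\le\alpha(v)\,\big((\rho-\rho')_+(\cV)\big)^{1/(n-1)}
 \quad\text{for all } v\in\cVdiv.
\end{equation}
\end{thmB}

Equality holds in \eqref{e-stab} when $\rho=\delta_v$ and $\rho'=0$.
For normal surfaces, existence and uniqueness hold for all measures
(Proposition~\ref{P-surf}), and for $\C[[x,y]]$ this is the
correspondence of \cite{FJ}. In dimension three, uniqueness fails for
polar measures (Example~\ref{E-polar}). We do not determine which
polar measures lie in the image of $\MA$ when $n\ge3$.

\medskip
In \cite[Chapter~8]{FJ}, atomic measures with suitable integral
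weights are matched with complete ideals. In general one needs
\emph{graded families}, that is, sequences of $\fm$-primary ideals
with $I_kI_l\subset I_{k+l}$.

\begin{corC}
Let $v_1,\dots,v_r\in\cVdiv$ and let $d_1,\dots,d_r>0$ be real
numbers. There exist $c_i>0$ such that the ideals
$I_k=\{\phi\ ;\ v_i(\phi)\ge kc_i\text{ for all }i\}$ satisfy
\[
 \lim_{k\to\infty}k^{1-n}e(I_k,\dots,I_k,J)=\sum_id_i\,v_i(J)
\]
for all $\fm$-primary ideals $J$. All graded families with this
property have the same asymptotic values $\lim_k v(I_k)/k$,
$v\in\cVdiv$.
\end{corC}

\medskip
Let us compare these results with earlier work. The tree theorem was
extended to all two-dimensional regular local rings by
Granja~\cite{Gra}; see Novacoski~\cite{Nov} for infima and
Shibata~\cite{Shi} for the parameterization by skewness. For normal
surface singularities, condition (iii) is known to characterize when
$\cV$ is a tree as a topological space (de Felipe~\cite{dF}), and when
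certain intersection numbers define an ultrametric~\cite{GGPR}. The
partial ordering is studied in \cite{GR,GGP}. We borrow from
\cite{GR,GGP,GGPR} the use of the inverse intersection matrix. To our
knowledge, the characterization of the ordered tree in Theorem~A is
new.

The operator $\MA$ was introduced for $\C[[x_1,\dots,x_n]]$ by
Boucksom, Favre and Jonsson~\cite{BFJ08}, who pointed to the problem
of finding fundamental solutions. In that setting our potentials are,
up to sign, their formal psh functions. We know of no earlier solution
of $\MA(g)=\rho$ for general $\rho$ when $n\ge3$, even for that ring.
The monomial case is a Minkowski problem for convex sets in a cone,
studied by Schneider~\cite{Sch}, and Y.~Wu~\cite{YWu} treats
torus-invariant valuations on affine cones. On projective varieties,
the non-Archimedean equation is solved in \cite{BFJ15,BJ22} by means
of the envelope property, which has recently been proved in wide
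generality \cite{LWu,FHX}. Theorem~B uses neither that property nor
resolution of singularities. As for Corollary~C, degree functions go
back to Rees~\cite{Rees} and Rees and Sharp~\cite{RS}, and were
extended to graded families by Cutkosky and Monta\~no~\cite{CM}; the
corollary solves the inverse problem.

Much of our method is adapted from pluripotential theory. The
variational approach comes from \cite{BBGZ,BFJ15}, its formulation
through maximizing sequences from \cite{BJ22,BJ23}, and the iterated
Cauchy--Schwarz inequality from B{\l}ocki~\cite{Blo}. The passage to
nonpolar measures is modeled on Cegrell's theory~\cite{Ceg}. The main
algebraic step is a local analogue of Siu's inequality for the volume
of a difference of nef divisors, which we prove by counting lengths.

\medskip
The paper has six sections. Section~\ref{S-gen} collects facts on
valuations and multiplicities, and Section~\ref{S-ineq} contains the
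inequality just mentioned. Potentials are studied in
Section~\ref{S-pot}. We solve the equation for measures of finite
energy and deduce Corollary~C in Section~\ref{S-rep1}, and we prove
Theorem~B in Section~\ref{S-rep2}. Theorem~A is proved in
Section~\ref{S-tree}.

\section{Generalities}\label{S-gen}

We first fix notation and state the results from commutative algebra
that we use. We then prove two properties of the Monge--Amp\`ere
measures of test functions.

\subsection{Setup}
Completion changes neither $\cV$ nor the $\fm$-primary ideals and
their multiplicities, so from now on $R$ is complete. We say
\emph{primary} for $\fm$-primary. The space $\cV$ is compact Hausdorff
for pointwise convergence. A \emph{measure} is a finite positive Radon
measure on $\cV$.

A \emph{model} $Y$ is the normalized blowup of a primary ideal $I$.
The components $E$ of its closed fiber are projective varieties of
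dimension $n-1$ over $R/\fm$. Set $b_E=\ord_E(\fm)$ and
$v_E=b_E^{-1}\ord_E\in\cV$. The $v_E$ are the \emph{Rees valuations}
of $I$, and $\cVdiv$ is the set of all of them as $I$ varies. An
element $\phi$ lies in the integral closure $\overline{I^k}$ iff
$v(\phi)\ge kv(I)$ for each Rees valuation $v$ of $I$
\cite[Chapter~10]{HS}. The same inequality then holds on all of $\cV$.

\subsection{Test functions}
Let $\cH\subset C(\cV)$ be the set of test functions and put
$\cD=\cH-\cH$. Since $g_{IJ}=g_I+g_J$, $g_{I+J}=\min\{g_I,g_J\}$ and
$g_\fm=1$, the $\Q$-vector space $\cD$ is a lattice containing the
rational constants. It separates points, as
$\nu(\phi)=\sup_k\nu(\phi R+\fm^k)$. By the Stone--Weierstrass
theorem, $\cD$ is dense in $C(\cV)$. The criterion for integral
closure shows that an element of $\cD$ that is nonnegative on $\cVdiv$
is nonnegative on $\cV$. Hence $\cVdiv$ is dense in $\cV$, and we may
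view $\cD$ as a space of functions on $\cVdiv$.

\subsection{Mixed multiplicities}
The mixed multiplicity $e(I_1,\dots,I_n)$ of primary ideals is
symmetric, and additive under products in each variable. We write
$I^{[p]}$ for $I$ repeated $p$ times, and $\ell$ for length. We need
the following facts.
\begin{itemize}
\item[(M1)] If all the $I_j$ are invertible on a model $Y$, then
\[
 e(I_1,\dots,I_n)=\sum_E\ord_E(I_n)\,
 (I_1\cO_Y\cdots I_{n-1}\cO_Y\cdot E),
\]
with intersection numbers taken over $R/\fm$. This is the polarized
form of Ramanujam's formula; see \cite[\S\S2.3--2.4]{BLQ}.
\item[(M2)] (Risler--Teissier \cite[17.2.2, 17.4.6]{HS}.) In an
$n$-dimensional Noetherian local ring with infinite residue field, a
general $\phi\in J$ satisfies $e(I;R/\phi R)=e(I^{[n-1]},J)$. For
$\phi'\in J$ also general, we have
$e(I;R/(\phi,\phi'))=e(I^{[n-2]},J^{[2]})$ if $n\ge3$, and
$e(\phi';R/\phi R)=e(J)$ if $n=2$.
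\item[(M3)] (Teissier, Rees--Sharp \cite{RS}, \cite[\S17.7]{HS}.) For
any list $K$ of $n-2$ primary ideals,
$e(I,J,K)^2\le e(I,I,K)\,e(J,J,K)$.
\item[(M4)] (Rees \cite[9.1.2]{HS}.) For each $I$ there is $c$ such
that $\overline{I^k}\subset I^{k-c}$ for all $k\ge c$.
\item[(M5)] (Cutkosky \cite[Theorem~6.5]{Cut}.) For a graded family,
the limits $\lim e(I_k)/k^n$ and $\lim n!\,\ell(R/I_k)/k^n$ exist and
are equal.
\end{itemize}

With $Y$ as in (M1), set
\[
 \MA(g_{I_1},\dots,g_{I_{n-1}})
 =\sum_Eb_E\,(I_1\cO_Y\cdots I_{n-1}\cO_Y\cdot E)\,\delta_{v_E}.
\]
This is a positive measure with finite support in $\cVdiv$,
independent of $Y$ by the projection formula. By (M1), mixed
multiplicities induce a symmetric $\Q$-multilinear form
$(u_1\cdots u_n)$ on $\cD$, and
\[
 (u\cdot h_1\cdots h_{n-1})=\int u\,d\MA(h_1,\dots,h_{n-1})
 \qquad(u\in\cD,\ h_j\in\cH).
\]
In particular the form is increasing in each variable on $\cH$. We
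write $\MA(h)=\MA(h,\dots,h)$ and $e(h)=(h^n)$. The atoms of
$\MA(g_I)$ are exactly the Rees valuations of $I$, because $I\cO_Y$ is
ample on the normalized blowup of $I$. Finally (M3) gives
\begin{equation}\label{e-hodge}
 (u^2\cdot h_1\cdots h_{n-2})\ge0\qquad(u\in\cD,\ h_j\in\cH).
\end{equation}

\subsection{Locality and comparison}

\begin{lemma}\label{L-loc}
If $h,h'\in\cH$, then $\MA(\min\{h,h'\})=\MA(h)$ on $\{h<h'\}$.
\end{lemma}

\begin{lemma}\label{L-comp}
Let $h,h'\in\cH$ and $t\in\Q_{>0}$. Then the function
$u=\min\{h,h'+t\}-\min\{h,h'\}$ takes values in $[0,t]$ and satisfies
$(u\cdot h'^{\,n-1})\le(u\cdot h^{n-1})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{L-loc}]
By scaling we may take $h=g_I$ and $h'=g_J$. Choose a model on which
$I$, $J$ and $I+J$ are invertible. At each point, $(I+J)\cO_Y$ equals
$I\cO_Y$ or $J\cO_Y$. If $v_E(I)<v_E(J)$, the second case cannot occur
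at a point of $E$. So $(I+J)\cO_Y=I\cO_Y$ near $E$, and the two
measures have the same mass at $v_E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L-comp}]
Let $s\ge0$ be rational and put $f=\min\{h,h'+s\}$. The measure
$\MA(f)$ has mass $(1\cdot f^{n-1})\le(1\cdot h^{n-1})$. By
Lemma~\ref{L-loc} it equals $\MA(h)$ on $\{h<h'+s\}$, and it equals
$\MA(h'+s)\ge\MA(h')$ on $\{h>h'+s\}$. Therefore
\[
 \MA(h')\{h-h'>s\}\le\MA(h)\{h-h'\ge s\}.
\]
Both sides are step functions of $s$. Since $u=\min\{(h-h')_+,t\}$, it
remains to integrate over $s\in[0,t]$.
\end{proof}

\section{An inequality for multiplicities}\label{S-ineq}

One can add test functions but not subtract them. The next result
provides a substitute for subtraction, with an error of second order.

\begin{theorem}\label{T-siu}
Given $h,f\in\cH$ and $\eps>0$, there exists $h'\in\cH$ such that
$h'\ge h-f$ on $\cV$ and
\[
 e(h')\le e(h)-n\,(h^{n-1}\cdot f)+\binom n2(h^{n-2}\cdot f^2)+\eps.
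\]
\end{theorem}

By scaling we may take $h=g_I$ and $f=g_J$. The ideals
$K_k=\fm\cap(\overline{I^k}:J^k)$ form a graded family, and
$g_{K_k}/k\ge g_I-g_J$. In view of (M5), the theorem follows by taking
$h'=g_{K_k}/k$ for large $k$, once we prove

\begin{lemma}
For primary ideals $I$ and $J$ we have
\[
 \limsup_{k\to\infty}\frac{n!}{k^n}\,\ell\big(R/(\overline{I^k}:J^k)\big)
 \le e(I)-n\,e(I^{[n-1]},J)+\binom n2e(I^{[n-2]},J^{[2]}).
\]
\end{lemma}

\begin{proof}
Passing to $R[X]_{\fm R[X]}$ preserves lengths, multiplicities, colon
ideals and integral closures \cite[\S8.4]{HS}, hence also the
conclusion of (M4). We may thus assume that the residue field is
infinite. Choose $\phi,\phi'\in J$ as in (M2), such that moreover
$v(\phi)=v(J)$ for every Rees valuation $v$ of $I$. The last condition
excludes only finitely many proper subspaces of $J/\fm J$.

Fix $k$, and set $Q=\overline{I^k}$ and $Q_i=Q:J^i$. By the criterion
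for integral closure, $Q_i=Q:\phi^i$. In an Artinian ring $A$ we have
$\ell(A/(0:a))=\ell(A)-\ell(A/aA)$. Applied to $A=R/Q_i$ and $a=\phi$,
this gives
\[
 \ell(R/Q_{i+1})=\ell(R/Q_i)-\ell(R/(Q_i,\phi)).
\]
Now $\phi'^{\,i}Q_i\subset Q$, so $(Q_i,\phi)\subset(Q,\phi):\phi'^{\,i}$.
The same identity, for $A=R/(Q,\phi)$ and $a=\phi'^{\,i}$, gives
\[
 \ell(R/(Q_i,\phi))\ge\ell(R/(Q,\phi))-\ell(R/(Q,\phi,\phi'^{\,i})).
\]
Summing over $0\le i<k$, we obtain
\begin{equation}\label{e-length}
 \ell(R/Q_k)\le\ell(R/Q)-k\,\ell(R/(Q,\phi))
 +\sum_{i=1}^{k-1}\ell(R/(Q,\phi,\phi'^{\,i})).
\end{equation}
By (M2) and (M4), the first two lengths on the right are
\[
 e(I)\frac{k^n}{n!}+O(k^{n-1})\quad\text{and}\quad
 e(I^{[n-1]},J)\frac{k^{n-1}}{(n-1)!}+O(k^{n-2}).
\]
If $n\ge3$, the $i$th term of the sum is at most
\[
 i\,\ell(R/(I^k,\phi,\phi'))
 =i\Big(e(I^{[n-2]},J^{[2]})\frac{k^{n-2}}{(n-2)!}+O(k^{n-3})\Big).
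\]
If $n=2$, it is at most $\ell(R/(\phi,\phi'^{\,i}))=i\,e(J)+O(1)$. In
both cases we conclude by multiplying \eqref{e-length} by $n!/k^n$.
\end{proof}

\section{Potentials}\label{S-pot}

We complete $\cH$ inside a Banach space of functions on $\cVdiv$, and
show that the norm is controlled by multiplicities. This allows us to
define $\MA$ on general potentials.

\subsection{The space $\cE$}
For $u:\cVdiv\to\R$ set
\[
 \|u\|=\sup\Big\{\int|u|\,d\MA(f)\ ;\ f\in\cH,\ e(f)\le1\Big\}.
\]
Every $v\in\cVdiv$ is an atom of some $\MA(f)$, so
\begin{equation}\label{e-eval}
 |u(v)|\le C_v\|u\|.
\end{equation}
Moreover $\|\cdot\|$ is lower semicontinuous for pointwise
convergence. Hence the functions of finite norm form a Banach space.
The norm is increasing in $|u|$, so $\min$ is a continuous operation.

By \eqref{e-hodge}, $e$ is convex along segments in $\cH$. Thus
$n(h\cdot f^{n-1})\le e(h)+(n-1)e(f)$ for $h,f\in\cH$. Scaling $h$,
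and testing with multiples of $h$, we get $\|h\|=e(h)^{1/n}$. As
$\MA(h_1,\dots,h_{n-1})\le\MA(\sum h_j)$, we also have
\begin{equation}\label{e-cont}
 |(u\cdot h_1\cdots h_{n-1})|\le\|u\|\Big(\sum_j\|h_j\|\Big)^{n-1}
 \qquad(u\in\cD,\ h_j\in\cH).
\end{equation}

\begin{definition}
The cone $\cE$ of \emph{potentials of finite energy} is the closure of
$\cH$ for the norm $\|\cdot\|$.
\end{definition}

The cone $\cE$ is stable under $\min$ and contains the nonnegative
constants. By \eqref{e-cont} the multilinear form extends continuously
to $\cE$, and then by linearity to $\cE-\cE$. The identity
$e(g)=\|g\|^n$, the inequality \eqref{e-hodge} and Lemma~\ref{L-comp}
extend to $\cE$ by continuity. For $u\in\cE-\cE$ and $h_j\in\cH$ we
still have $(u\cdot h_1\cdots h_{n-1})=\int u\,d\MA(h_1,\dots,h_{n-1})$.
It follows that $(u\cdot g_1\cdots g_{n-1})\ge0$ whenever $u\ge0$ and
$g_j\in\cE$.

In particular, for $g\in\cE$ the functional $u\mapsto(u\cdot g^{n-1})$
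on $\cD$ is positive. It is given by a unique measure $\MA(g)$, which
depends weakly continuously on $g$.

\subsection{The main estimate}
For $g,g'\in\cE$ and $u=g-g'$, set
\[
 W(g,g')=(u\cdot g^{n-1})-(u\cdot g'^{\,n-1})
 =\sum_{j=0}^{n-2}(u^2\cdot g^j\cdot g'^{\,n-2-j}).
\]
Each term of the sum is nonnegative.

\begin{proposition}\label{P-est}
If $\|g\|,\|g'\|\le M$, then $\|g-g'\|\le C\,W(g,g')^{1/2^{n-1}}$,
where $C$ depends only on $n$ and $M$.
\end{proposition}

\begin{proof}
By continuity we may assume $g,g'\in\cH$. Put $m=\min\{g,g'\}$.
Splitting the integral $W(g,g')=\int(g-g')\,d(\MA(g)-\MA(g'))$
according to the sign of $g-g'$ and using Lemma~\ref{L-loc}, we get
$W(g,g')=W(g,m)+W(g',m)$. Since $|g-g'|=(g-m)+(g'-m)$, it suffices to
treat the case $u=g-g'\ge0$.

Fix $f\in\cH$ with $e(f)\le1$, and set
$a_p=(u^2\cdot f^p\cdot(g+g')^{n-2-p})$ for $0\le p\le n-2$. Then
$a_0\le2^{n-2}W(g,g')$. For $p<n-2$, let $T$ stand for
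$f^p\cdot(g+g')^{n-3-p}$. We have
\[
 a_{p+1}=(u\cdot f\cdot g\cdot T)-(u\cdot f\cdot g'\cdot T).
\]
By \eqref{e-hodge}, the Cauchy--Schwarz inequality and \eqref{e-cont},
\[
 (u\cdot f\cdot g\cdot T)^2\le(u^2\cdot g\cdot T)(f^2\cdot g\cdot T)\le Ca_p,
\]
and likewise for $g'$. Thus $a_{p+1}\le Ca_p^{1/2}$. One more
application of the Cauchy--Schwarz inequality gives
$\int u\,d\MA(f)=(u\cdot f\cdot f^{n-2})\le a_{n-2}^{1/2}$, and the
result follows.
\end{proof}

\subsection{Monotone limits}
If $g\ge g'$ in $\cE$, then expanding $e(g)-e(g')$ gives
\begin{equation}\label{e-mono}
 W(g,g')\le((g-g')\cdot g^{n-1})\le e(g)-e(g').
\end{equation}

\begin{lemma}\label{L-mono}
A monotone net in $\cE$ of bounded norm converges in norm. The
pointwise limit of any pointwise convergent net in $\cE$ of bounded
norm belongs to $\cE$.
\end{lemma}

\begin{proof}
Along a monotone net of bounded norm, $e$ converges. The net is then
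Cauchy by \eqref{e-mono} and Proposition~\ref{P-est}. For the second
statement, write $\lim g_i=\sup_i\inf_{j\ge i}g_j$. Each infimum is
the limit of a decreasing net of finite minima, so the first statement
applies twice.
\end{proof}

\subsection{General potentials}
Let $\cP$ be the set of all potentials, that is, the closure of $\cH$
in $\R^{\cVdiv}$. It is a convex cone, and it contains $\cE$ by
\eqref{e-eval}. For $g\in\cP$ and $k\ge1$, the truncation
$g_k=\min\{g,k\}$ lies in $\cE$ by Lemma~\ref{L-mono}. For $f\in\cH$,
the number $\int f\,d\MA(g_k)=(f\cdot g_k^{n-1})$ increases with $k$.

\begin{definition}
A potential $g$ has \emph{finite mass} if the masses of the measures
$\MA(g_k)$ are bounded. In that case $\MA(g)$ is their weak limit.
\end{definition}

For $g\in\cE$ this agrees with the previous definition, by
Lemma~\ref{L-mono}.

\section{Representation Theorem I}\label{S-rep1}

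We now solve the Monge--Amp\`ere equation in $\cE$ and study the
potentials of atomic measures. These are then used to prove the
stability estimate.

\subsection{Measures of finite energy}
A measure $\rho$ has \emph{finite energy} if
\[
 \|\rho\|_*:=\sup\Big\{\int h\,d\rho\ ;\ h\in\cH,\ \|h\|\le1\Big\}<\infty.
\]

\begin{theorem}\label{T-fin}
The operator $\MA$ is a bijection from $\cE$ onto the set of measures
of finite energy, and $\|\MA(g)\|_*=\|g\|^{n-1}$.
\end{theorem}

\begin{proof}
We have $(h\cdot g^{n-1})\le\|h\|\,\|g\|^{n-1}$, with equality in the
limit $h\to g$. This proves the formula for the norm. Suppose
$\MA(g)=\MA(g')$. Approximating $g-g'$ by elements of $\cD$ gives
$W(g,g')=0$, so $g=g'$ by Proposition~\ref{P-est}.

Now let $\rho$ have finite energy, and set
$F(h)=\int h\,d\rho-e(h)/n$ for $h\in\cH$. As
$F(h)\le\|\rho\|_*\|h\|-\|h\|^n/n$, the supremum $S$ of $F$ is finite,
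and a sequence $(h_j)$ with $F(h_j)\to S$ is bounded in norm.

\smallskip\noindent\textbf{Step 1}: $(h_j)$ converges.
For $h,h'\in\cH$, the second derivative of the polynomial
$t\mapsto e(th+(1-t)h')$ on $[0,1]$ is at least
$n(n-1)\min\{t,1-t\}^{n-2}\,W(h,h')$. Hence there is $c_n>0$ with
\[
 S\ge F\Big(\frac{h_i+h_j}2\Big)\ge\frac{F(h_i)+F(h_j)}2+c_nW(h_i,h_j).
\]
By Proposition~\ref{P-est}, $h_j$ converges in norm to some $g\in\cE$.

\smallskip\noindent\textbf{Step 2}: $\MA(g)=\rho$.
Fix $f\in\cH$, put $\Lambda_j=\int f\,d\rho-(f\cdot h_j^{n-1})$, and
let $t\in(0,1)$ be rational. Then
\[
 S\ge F(h_j+tf)\ge F(h_j)+t\Lambda_j-Ct^2,
\]
where $C$ is independent of $j$ and $t$ by \eqref{e-cont}.
Theorem~\ref{T-siu}, applied to $h_j$ and $tf$ with $\eps=t^2$, gives
$h'\in\cH$ such that
\[
 S\ge F(h')\ge F(h_j)-t\Lambda_j-Ct^2.
\]
Letting $j\to\infty$ and then $t\to0$, we find
$\int f\,d\rho=(f\cdot g^{n-1})$. Since $\cD$ is dense in $C(\cV)$,
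this completes the proof.
\end{proof}

\subsection{Skewness}
Let $\nu\in\cV$ and $A_k=\{\phi\ ;\ \nu(\phi)\ge k\}$. The test
function $g_{A_k}/k$ is at least $1$ at $\nu$. Conversely, if $g_I/q$
is at least $1$ at $\nu$, then $I^p\subset A_{pq}$ for all $p$. Hence
$\vol(\nu)=\inf\{e(h)\ ;\ h\in\cH,\ h(\nu)\ge1\}$, that is,
$\|\delta_\nu\|_*=\vol(\nu)^{-1/n}$.

So $\delta_\nu$ has finite energy iff $\alpha(\nu)<\infty$, and this
holds on $\cVdiv$ by \eqref{e-eval}. For such $\nu$, let $G_\nu\in\cE$
be the potential of $\delta_\nu$. The formula
$g(\nu)=(g\cdot G_\nu^{n-1})$ extends evaluation at $\nu$ continuously
from $\cH$ to $\cE$. The extension commutes with $\min$, and it is the
usual evaluation when $\nu\in\cVdiv$. Theorem~\ref{T-fin} gives
\begin{equation}\label{e-skew}
 G_\nu(\nu)=e(G_\nu)=\alpha(\nu).
\end{equation}

\begin{lemma}\label{L-dom}
Suppose $g\in\cE$ and $\MA(g)=\sum_1^rd_i\delta_{\nu_i}$ with
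$\alpha(\nu_i)<\infty$. If $g'\in\cE$ and $g'(\nu_i)\ge g(\nu_i)$ for
all $i$, then $g'\ge g$. In particular $G_\nu\le\alpha(\nu)$.
\end{lemma}

\begin{proof}
For $m=\min\{g,g'\}$, \eqref{e-mono} gives
$W(g,m)\le\sum d_i(g-m)(\nu_i)=0$. Thus $m=g$.
\end{proof}

\subsection{Stability}

\begin{proposition}\label{P-stab}
The estimate \eqref{e-stab} holds for $g,g'\in\cE$, with
$\rho=\MA(g)$ and $\rho'=\MA(g')$.
\end{proposition}

\begin{proof}
Suppose $\eps>0$ and $g(v)-g'(v)>\eps\alpha(v)$. Put
$g''=g'+\eps G_v$. By \eqref{e-skew} we can choose a rational $t$ with
$0<t<g(v)-g''(v)$. The function $u=\min\{g,g''+t\}-\min\{g,g''\}$ is
nonnegative and $u(v)=t$. By Lemma~\ref{L-comp},
\[
 (u\cdot g^{n-1})\ge(u\cdot g''^{\,n-1})
 \ge(u\cdot g'^{\,n-1})+\eps^{n-1}(u\cdot G_v^{n-1})
 =(u\cdot g'^{\,n-1})+\eps^{n-1}t.
\]
On the other hand, $u$ is a limit in norm of functions $u_j\in\cD$
with values in $[0,t]$. Therefore
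\[
 (u\cdot g^{n-1})-(u\cdot g'^{\,n-1})=\lim_j\int u_j\,d(\rho-\rho')
 \le t\,(\rho-\rho')_+(\cV).
\]
We conclude that $\eps^{n-1}\le(\rho-\rho')_+(\cV)$.
\end{proof}

\subsection{Graded families}

\begin{proof}[Proof of Corollary~C]
For any graded family $(I_k)$, the functions $h_k=g_{I_k}/k$ converge
pointwise to $g_\bullet=\inf h_k$, and $h_{k!}$ decreases. By
Lemma~\ref{L-mono}, $g_\bullet\in\cE$ and $e(h_{k!})\to e(g_\bullet)$.
By (M5), \eqref{e-mono} and Proposition~\ref{P-est}, the whole
sequence $h_k$ converges to $g_\bullet$ in norm. So the limit in the
corollary equals $\int g_J\,d\MA(g_\bullet)$, and the required
property means $\MA(g_\bullet)=\rho:=\sum d_i\delta_{v_i}$. Uniqueness
now follows from Theorem~\ref{T-fin}.

For existence, let $g\in\cE$ solve $\MA(g)=\rho$ and set
$c_i=g(v_i)$. Proposition~\ref{P-stab} gives
$g\ge d_i^{1/(n-1)}G_{v_i}$, so $c_i>0$. Define $I_k$ as in the
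statement. Then $h_k\ge g$ by Lemma~\ref{L-dom}, so $g_\bullet\ge g$.
Conversely, $g$ is a limit of test functions $g_I/q$ that are at least
$c_i$ at each $v_i$: add small constants to any approximating
sequence. For such a function $I\subset I_q$, so $g_I/q\ge g_\bullet$.
Hence $g=g_\bullet$.
\end{proof}

\section{Representation Theorem II}\label{S-rep2}

We pass from measures of finite energy to nonpolar measures by
approximation in total variation.

\subsection{Polar sets}
The following lemma plays the part of Rainwater's lemma in \cite{Ceg}.

\begin{lemma}\label{L-polar}
A measure is nonpolar iff it is the limit, in total variation, of an
increasing sequence of measures of finite energy.
\end{lemma}

\begin{proof}
Let $\rho$ have finite energy, and let $(h_j)$ be an increasing
sequence in $\cH$ that is bounded at each point of $\cVdiv$. As
$\MA(1)$ has finite support, $(h_j\cdot1^{n-1})\le C$. By
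monotonicity, $e(\min\{h_j/k,1\})\le(h_j\cdot1^{n-1})/k\le C/k$. Hence
\[
 \rho\{\sup h_j=\infty\}\le\lim_j\int\min\{h_j/k,1\}\,d\rho
 \le\|\rho\|_*(C/k)^{1/n}
\]
for all $k$. So $\rho$ is nonpolar, and so is any limit of such
measures in total variation.

Conversely, let $\rho$ be nonpolar and fix $\eps>0$. The set
\[
 K=\Big\{\theta\in L^\infty(\rho)\ ;\ 0\le\theta\le1,\
 \int(1-\theta)\,d\rho\le\eps\Big\}
\]
is convex and weak-$*$ compact. We claim that $\theta\rho$ has finite
energy for some $\theta\in K$. Suppose not, and put $N=4^j\rho(\cV)$.
By compactness there are $f_1,\dots,f_r\in\cH$ of norm at most $1$
with $\max_i\int f_i\theta\,d\rho>N$ for all $\theta\in K$. Separate
the image of $K$ in $\R^r$ from $(-\infty,N]^r$ by a hyperplane. This
gives a convex combination $h_j$ of the $f_i$, with rational
coefficients, such that $\int h_j\theta\,d\rho>N$ on $K$. The
indicator function of $\{h_j\le4^j\}$ is then not in $K$, so
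$\rho\{h_j>4^j\}>\eps$.

The series $\sum2^{-j}h_j$ converges on $\cVdiv$ by \eqref{e-eval}. It
diverges on the set $\limsup_j\{h_j>4^j\}$, which has measure at least
$\eps$. This contradiction proves the claim. If $\theta_i$ is obtained
for $\eps=1/i$, the measures $\max\{\theta_1,\dots,\theta_i\}\rho$
have the required properties.
\end{proof}

\subsection{Proof of Theorem B}
The main point is that truncations converge in a strong sense.

\begin{proposition}\label{P-tv}
Let $g$ be a potential of finite mass such that $\rho=\MA(g)$ is
nonpolar. Then $\rho_k=\MA(g_k)$ converges to $\rho$ in total
variation.
\end{proposition}

We postpone the proof and deduce the theorem.

\begin{proof}[Proof of Theorem~B]
Let $g,g'$ be potentials of finite mass with nonpolar measures
$\rho,\rho'$. Apply Proposition~\ref{P-stab} to $g_k,g'_k$ and let
$k\to\infty$. By Proposition~\ref{P-tv} we obtain \eqref{e-stab},
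which implies uniqueness.

Given a nonpolar $\rho$, choose measures $\rho^i$ of finite energy
increasing to $\rho$, and let $g^i\in\cE$ be their potentials. By
Proposition~\ref{P-stab}, the sequence $g^i$ is increasing and
$g^i(v)\le\alpha(v)\rho(\cV)^{1/(n-1)}$. Its limit $g$ is thus a
potential. For each $k$, the truncations $g^i_k$ converge to $g_k$ in
norm by Lemma~\ref{L-mono}. For $f\in\cH$ we get
\[
 \sup_k(f\cdot g_k^{n-1})=\sup_{i,k}(f\cdot(g^i_k)^{n-1})
 =\sup_i\int f\,d\rho^i=\int f\,d\rho.
\]
So $g$ has finite mass and $\MA(g)=\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-tv}]
Let $j\le k$ be positive integers. For $h\in\cH$, write
$h_j=\min\{h,j\}$ and $h_k=\min\{h,k\}$. By Lemma~\ref{L-loc},
$\MA(h_j)$ and $\MA(h_k)$ agree on $\{h<j\}$. Outside this set
$h_j/j=1$. Therefore
\[
 |\MA(h_k)-\MA(h_j)|(\cV)\le\frac1j\int h_j\,d(\MA(h_k)+\MA(h_j))
 \le\frac2j\,(h_j\cdot h_k^{n-1}).
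\]
Let $h\to g_k$ in norm. Total variation is weakly lower
semicontinuous, so
\[
 |\rho_k-\rho_j|(\cV)\le2(\chi_j\cdot g_k^{n-1}),\qquad\chi_j:=g_j/j.
\]
Fix $\eps>0$. By Lemma~\ref{L-polar} there is $\rho'\le\rho$ of finite
energy with $(\rho-\rho')(\cV)\le\eps$. If $f\in\cH$ and $f\le1$, then
\[
 (f\cdot g_k^{n-1})\le\int f\,d\rho\le\|\rho'\|_*\|f\|+\eps.
\]
As $\chi_j$ is a limit of such functions $f$, we get
$(\chi_j\cdot g_k^{n-1})\le\|\rho'\|_*\|\chi_j\|+\eps$. Finally
\[
 \|\chi_j\|^n\le(1\cdot\chi_j^{n-1})\le j^{1-n}\rho(\cV)\to0.
\]
Thus $(\rho_k)$ is Cauchy in total variation, and its limit is its
weak limit $\rho$.
\end{proof}

\begin{example}\label{E-polar}
Let $R=\C[[x,y,z]]$, $a\in\Q_{>0}$ and
$g(\nu)=\min\{a\nu(y),\nu(z)/a\}$. For large $k$ we have
$g_k(\nu)=\min\{k\nu(x),a\nu(y),\nu(z)/a\}$. The measure $\MA(g_k)$ is
carried by the monomial valuation with weights $(1,k/a,ka)$. There
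$g_k$ equals $k=e(g_k)$, so the mass is $1$. Hence $\MA(g)$ is the
Dirac mass at the valuation $\phi\mapsto\ord_x\phi(x,0,0)$, for every
$a$.
\end{example}

\section{Tree structures}\label{S-tree}

In this section $R$ is normal. We first rule out $n\ge3$. For $n=2$ we
express $\MA$ through dual graphs, and translate the partial ordering
into a statement about the potentials $G_\nu$.

\subsection{Higher dimensions}

\begin{lemma}\label{L-high}
The poset $\cV$ contains a copy of $\R_{>0}^{n-1}$ with the product
order. In particular it is not a tree when $n\ge3$.
\end{lemma}

\begin{proof}
Let $Y$ be the normalized blowup of $\fm$ and $E$ a component of its
closed fiber. Choose a closed point $y\in E$ that lies on no other
component and at which $Y$ and $E$ are regular. Pick $x\in\fm$
generating $\fm\cO_{Y,y}$, and regular parameters $z_1,\dots,z_n$ at
$y$ with $E=\{z_1=0\}$. Since $R$ is normal, $\cO_{Y,y}$ is a
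localization of a subring of $R[1/x]$. After multiplying by units we
may thus write $z_i=\phi_i/x^k$ with $\phi_i\in R$.

The monomial valuation on $\cO_{Y,y}$ with weights
$(1/b_E,s_2,\dots,s_n)$ restricts to an element $\nu_s\in\cV$. It
increases with $s$, and $\nu_s(\phi_i)=s_i+k$ for $i\ge2$. So
$\nu_s\le\nu_{s'}$ iff $s\le s'$.
\end{proof}

\subsection{Dual graphs}
From now on $n=2$. A \emph{good resolution} is a regular model $Y$ on
which $\fm$ is invertible, whose closed fiber has simple normal
crossings, and in which two components meet in at most one point. We
use the following results of Lipman \cite{Lip69,Lip78}. Every model is
dominated by a good resolution. The intersection matrix $(E\cdot E')$
is negative definite, and a divisor of positive degree on every $E$ is
ample. The dual graph $\Gamma_Y$ is connected. A morphism between good
resolutions is a composition of point blowups, so the existence of a
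cycle in $\Gamma_Y$ does not depend on $Y$. We identify the vertex $E$
with $v_E$.

Let $Z$ be a $\Q$-divisor supported on the closed fiber. If $-Z$ is
ample, then $\cO_Y(-kZ)=I\cO_Y$ for some $k$ and some primary ideal
$I$, and we attach to $Z$ the function $g_I/k$. By linearity, every
$Z$ gives a function $u\in\cD$ with $Z=\sum u(E)b_EE$. We say that $u$
is \emph{determined on} $Y$. Each element of $\cD$ is determined on
all sufficiently high $Y$. The value $u(\nu)$ is computed on a local
equation of $Z$ at the center of $\nu$. It is therefore a linear
combination, with positive coefficients independent of $u$, of the
values $u(E)$ for the one or two components $E$ containing that
center.

The operator $\MA$ is now linear, and $\MA(u)$ has mass
$-b_E(Z\cdot E)$ at $E$. Put $c_{EE'}=b_Eb_{E'}(E\cdot E')$. Expanding
$Z\cdot E$, we obtain
\begin{equation}\label{e-graph}
 \MA(u)=Lu+u\MA(1),\qquad
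 Lu\{E\}:=\sum_{E'\ne E}c_{EE'}\,(u(E)-u(E')).
\end{equation}
Thus $L$ is the Laplacian of $\Gamma_Y$ with conductances $c_{EE'}$.
We call $c_{EE'}(u(E)-u(E'))$ the \emph{current} of $u$ from $E$ to
$E'$.

By negative definiteness, each $v\in\cVdiv$ has a unique function
$u_v\in\cD$ with $\MA(u_v)=\delta_v$, and $u_v$ is determined on any
$Y$ having $v$ as a vertex. If $Z$ is its divisor, then $-Z$ is nef,
hence a limit of ample $\Q$-divisors. So $u_v$ is a uniform limit of
test functions, and $u_v=G_v$.

\begin{proposition}\label{P-surf}
Every potential has finite mass, and $\MA$ is a homeomorphism from
$\cP$, with pointwise convergence, onto the set of all measures, with
the weak topology.
\end{proposition}

\begin{proof}
For $g\in\cP$ and $u\in\cD$ we have
$(u\cdot g_k)=\int g_k\,d\MA(u)$. So $g$ has finite mass and
\begin{equation}\label{e-sym}
 \int u\,d\MA(g)=\int g\,d\MA(u).
\end{equation}
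The right side is a finite sum, so $\MA$ is continuous. Taking $u=u_v$
gives $g(v)=\int u_v\,d\MA(g)$. Hence $\MA$ is injective, with
continuous inverse on its image. Given a measure $\rho$, approximate
it weakly by measures with finite support in $\cVdiv$. Their
potentials converge pointwise to $g(v)=\int u_v\,d\rho$. Then
$g\in\cP$, and $\MA(g)=\rho$ by continuity.
\end{proof}

\begin{remark}
For $R=\C[[x,y]]$, the formula for mixed multiplicities in
\cite[Chapter~8]{FJ} says that $\MA(g_I)$ is the Laplacian of $g_I$.
By \eqref{e-sym}, $\cP$ then consists of the restrictions to $\cVdiv$
of the positive tree potentials, and $\MA$ is the Laplace operator.
\end{remark}

\subsection{Partial ordering}
We can now define $G_\nu=\MA^{-1}(\delta_\nu)$ for every $\nu\in\cV$.
It depends continuously on $\nu$, and $\int G_\nu\,d\MA(1)=1$ by
\eqref{e-sym}.

\begin{lemma}\label{L-order}
Let $\mu,\nu\in\cV$. Then:
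\begin{itemize}
\item[(a)] $\mu\le\nu$ iff $G_\mu\le G_\nu$;
\item[(b)] $\alpha(\nu)=\sup G_\nu$;
\item[(c)] if $\mu\le\nu$ and $\alpha(\mu)<\infty$, then
$G_\mu=\min\{G_\nu,\alpha(\mu)\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $G_\nu(v)=u_v(\nu)$, and $u_v$ is increasing on $\cV$, being a
uniform limit of test functions. Conversely, $h(\nu)=\int G_\nu\,d\MA(h)$
for $h\in\cH$. This proves (a).

Put $s=\sup G_\nu$. Lemma~\ref{L-dom} gives $s\le\alpha(\nu)$. If
$s<\infty$, then $G_\nu\in\cE$ and
$\alpha(\nu)=e(G_\nu)\le s\,(1\cdot G_\nu)=s$. This proves (b).

For (c), let $g=\min\{G_\nu,\alpha(\mu)\}\in\cE$. Then $g\ge G_\mu$ by
(a) and (b), while
\[
 e(g)\le\alpha(\mu)\int G_\nu\,d\MA(1)=\alpha(\mu)=e(G_\mu).
\]
By \eqref{e-mono} and Proposition~\ref{P-est}, $g=G_\mu$.
\end{proof}

Suppose that $\fm$ has a single Rees valuation $v_0$, and put
$t_0=1/e(\fm)$. Then $\MA(1)=e(\fm)\delta_{v_0}$. So $G_{v_0}$ is the
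constant $t_0$, and $G_\nu(v_0)=t_0$ for all $\nu$. For a vertex $v$
of $\Gamma_Y$, \eqref{e-graph} becomes
\begin{equation}\label{e-current}
 LG_v=\delta_v-\delta_{v_0}.
\end{equation}

\subsection{Proof of Theorem A}
By Lemma~\ref{L-high} we may assume $n=2$.

\smallskip\noindent\textbf{Step 1}: (ii) and (iii) imply that $\cV$ is
a tree. Let $v\in\cVdiv$, let $t\ge t_0$ be rational, and put
$g=\min\{G_v,t\}\in\cD$. We claim that $\MA(g)$ is a Dirac mass. This
is clear if $t\ge\alpha(v)$, so assume $t<\alpha(v)=G_v(v)$. Choose
$Y$ having $v$ as a vertex and on which $g$ is determined. Since
$\Gamma_Y$ has no cycle, \eqref{e-current} shows that $G_v$ has
current $1$ along the path from $v$ to $v_0$, and current $0$ on all
other edges. In particular $G_v\ge t_0$.

No edge $EE'$ satisfies $G_v(E)<t<G_v(E')$. Otherwise the nonnegative
functions $t-g$ and $G_v-g$, which are determined on $Y$, would both
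be positive at a valuation centered at $E\cap E'$, whereas their
minimum vanishes identically. So $G_v=t$ at some vertex $w$ of the
path. Then $Lg=\delta_w-\delta_{v_0}$, and $\MA(g)=\delta_w$ by
\eqref{e-graph}. This proves the claim.

The set of Dirac masses is weakly closed and $\cVdiv$ is dense. By
Proposition~\ref{P-surf}, for every $\nu\in\cV$ we have $G_\nu\ge t_0$,
and for every real $t\ge t_0$ there is $\nu_t\in\cV$ with
\[
 G_{\nu_t}=\min\{G_\nu,t\}.
\]
Set $\nu_\infty=\nu$. By Lemma~\ref{L-order}, $v_0$ is the least
element of $\cV$. Moreover $t\mapsto\nu_t$ is an order embedding of
$[t_0,\alpha(\nu)]$ into $\{\mu\ ;\ \mu\le\nu\}$, with
$\alpha(\nu_t)=t$, and its image contains every $\mu\le\nu$ of finite
skewness. If $\mu\le\nu$ and $\alpha(\mu)=\infty$, then $\mu_t\le\nu$
has skewness $t$ for all finite $t\ge t_0$. Thus $\mu_t=\nu_t$ for all
such $t$, which gives $\mu=\nu$. So the embedding is onto.

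It follows that $\alpha$ maps each order-convex chain isomorphically
onto an interval. Hence $\cV$ is a tree. By compactness, the pointwise
supremum of a chain belongs to $\cV$. The lower bounds of a nonempty
subset form a nonempty closed chain, which therefore has a largest
element.

\smallskip\noindent\textbf{Step 2}: if $\cV$ is a tree, then (ii)
holds. Let $\nu_0$ be the root and $v$ a Rees valuation of $\fm$. The
functions $G_{\nu_0}\le G_v$ have the same integral against $\MA(1)$,
so they agree at all Rees valuations of $\fm$. If $w$ is another such
valuation, we get
\[
 W(G_v,G_w)=(G_v-G_w)(v)-(G_v-G_w)(w)=0,
\]
so $v=w$. Call this valuation $v_0$. By Lemma~\ref{L-order}(c),
$G_{\nu_0}$ is constant, hence equal to $t_0$. Thus $\nu_0=v_0$, and
$G_\nu\ge t_0$ for all $\nu$.

\smallskip\noindent\textbf{Step 3}: if $\cV$ is a tree, then (iii)
holds. Fix $Y$ and a vertex $v$. By Lemma~\ref{L-order}, $\alpha$ maps
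$\{\mu\ ;\ \mu\le v\}$ isomorphically onto the set of
$t\in[t_0,\alpha(v)]$ for which $\MA(\min\{G_v,t\})$ is a Dirac mass.
This set is closed, contains both endpoints, and is isomorphic to an
interval. So it is all of $[t_0,\alpha(v)]$.

Take $t\in(t_0,\alpha(v))$ different from the values of $G_v$ at the
vertices. Put $g=\min\{G_v,t\}$ and write $\MA(g)=\delta_\mu$. For $u$
determined on $Y$, \eqref{e-sym}, \eqref{e-graph} and the symmetry of
$L$ give
\[
 u(\mu)=\int g\,d\MA(u)=\int u\,d(Lg+\delta_{v_0}),
\]
where $Lg$ is computed from the values of $g$ at the vertices. Hence
$Lg+\delta_{v_0}$ is supported on at most two vertices. On the other
hand, by \eqref{e-current} its mass at $E$ equals
$\sum c_{EE'}|G_v(E')-t|$, where $E'$ runs over the neighbors of $E$
on the other side of the level $t$. So it charges both ends of every
edge that crosses this level. As $\Gamma_Y$ is connected and has no
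multiple edges, exactly one edge does so. Summing \eqref{e-current}
over $\{G_v>t\}$ shows that the current through that edge is $\pm1$.
Since $t$ was arbitrary, all currents of $G_v$ are integers.

Now let $EE'$ be an edge and put $u=G_{v_E}-G_{v_{E'}}$. Then
$Lu=\delta_{v_E}-\delta_{v_{E'}}$, and the current $i_\gamma$ of $u$
through each edge $\gamma$ is an integer. If $i$ is the current from
$E$ to $E'$, summation by parts gives
\[
 0<\sum_\gamma\frac{i_\gamma^2}{c_\gamma}=u(E)-u(E')=\frac i{c_{EE'}}.
\]
The sum contains the term $i^2/c_{EE'}$. So $i=1$ and all other
currents vanish. Since $u(E)\ne u(E')$, removing the edge $EE'$
disconnects $\Gamma_Y$. This holds for every edge, so $\Gamma_Y$ has
no cycle. \qed

\end{document}
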